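\documentclass[reqno, 11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amssymb, amsthm, bm}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\bias}{bias}

\title{Testing affine patterns with restricted differences}
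\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime and let $D\subseteq\F_p$. We study translation-invariant linear patterns in $\F_p^n$ whose directions must have all their coordinates in $D$. The basic example is a $k$-term arithmetic progression with common difference in $\{0,1,\dots,k-1\}^n$. Properties defined by such patterns need not be affine-invariant, so the known testability theorems do not apply to them. For patterns with $m\le p$ points, and sets $D$ that contain $0$ and a cube of dimension $m-1$, we prove three results.
\begin{enumerate}
\item The induced removal lemma holds. Hence every property defined by forbidding colorings of such patterns is proximity oblivious-testable with $m$ queries.
\item A bounded function with a large pattern count correlates with the product of a polynomial phase and a function whose Fourier transform is supported on vectors of bounded weight.
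\item A dense set contains a positive proportion of all restricted $k$-term progressions, and it contains a nontrivial one as soon as its density exceeds $\exp(-c(\log\log\log n)^c)$.
\end{enumerate}
The last two results extend theorems of Bhangale, Khot, Liu, and Minzer from three-term progressions to progressions of every length. The main step is an inverse theorem for Gowers norms taken along a random set of coordinates.
\end{abstract}

\maketitle

\section{Introduction}

A property of functions $f\colon\F_p^n\to[R]$ is testable if a constant number of random queries distinguish the functions that have it from those that are \emph{$\epsilon$-far} from it, meaning that more than an $\epsilon$-fraction of the values must be changed. The model example is the linearity test of Blum, Luby, and Rubinfeld \cite{BLR93}. Tidor and Zhao \cite{TZ22} completed a long line of work by classifying the testable properties that are invariant under all linear automorphisms of $\F_p^n$. In particular, every property defined by forbidding colorings of linear patterns is testable.

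This theory depends on the freedom to choose directions uniformly from $\F_p^n$. Here we ask what remains true when the coordinates of each direction are confined to a subset $D\subseteq\F_p$. The symmetries that are left are translations and permutations of the coordinates. The Gowers norms no longer control pattern counts, since even a threshold function of the Hamming weight can bias them. Two representative problems are to test whether a coloring avoids a given colored $k$-term progression with difference in $D^n$, and to count such progressions in a dense set. We solve both under the following hypothesis.

\begin{defn}\label{def-rich}
A set $D\subseteq\F_p$ is \emph{$m$-rich} if $0\in D$ and there are $a_0\in\F_p$ and nonzero $a_1,\dots,a_{m-1}\in\F_p$ such that $a_0+\sum_{j}\varepsilon_ja_j\in D$ for all $\varepsilon\in\{0,1\}^{m-1}$.
\end{defn}

The interval $\{0,1,\dots,m-1\}$ is $m$-rich for every $p\geq m$. By Szemer\'edi's cube lemma, so is every set that contains $0$ and has a fixed positive density, once $p$ is large.

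A \emph{$D$-restricted pattern} with $m$ points is given by distinct forms $L_i(x,y)=x+\sum_t c_{it}y_t$ for $i\in[m]$, where $x$ ranges over $\F_p^n$ and each $y_t$ ranges over $D^n$. Following Goldreich and Ron \cite{GR11}, a property is \emph{proximity oblivious-testable} (PO-testable) if one test, not depending on $\epsilon$, accepts every function with the property and rejects every $\epsilon$-far function with probability at least $\delta(\epsilon)>0$.

\begin{thm}\label{thm-test}
Let $2\le m\le p$ and let $D\subseteq\F_p$ be $m$-rich. Every property of functions $\F_p^n\to[R]$ that is defined by forbidding a set of colored $D$-restricted patterns with $m$ points is PO-testable with $m$ queries.
\end{thm}

Our second result concerns Szemer\'edi's theorem with restricted differences.

\begin{thm}\label{thm-ap}
Let $3\le k\le p$, let $D\subseteq\F_p$ be $k$-rich, and let $A\subseteq\F_p^n$ have density at least $\delta>0$.
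\begin{enumerate}[(i)]
\item There is $c(p,k,\delta)>0$ such that $x,x+y,\dots,x+(k-1)y$ all lie in $A$ for at least a $c(p,k,\delta)$-fraction of the pairs $(x,y)\in\F_p^n\times D^n$.
\item There is $c=c(p,k)>0$ such that if $n$ is large and $\delta\ge\exp(-c(\log\log\log n)^c)$, then $A$ contains such a progression with $y\ne0$.
\end{enumerate}
\end{thm}

Behind Theorems \ref{thm-test} and \ref{thm-ap}(i) is a description of all functions that affect the count of a restricted pattern. We write $e(t)=\exp(2\pi it/p)$. A function on $\F_p^n$ has \emph{level at most $K$} if its Fourier transform is supported on vectors with at most $K$ nonzero coordinates.

\begin{thm}[Inverse theorem]\label{thm-inverse}
Let $2\le m\le p$, let $\nu$ be a probability distribution on $\F_p$ with $m$-rich support, and let $L_1,\dots,L_m$ be forms as above. For every $\delta>0$ there are $K$ and $c>0$ such that the following holds for all $n$. Let $x\in\F_p^n$ be uniform and let all coordinates of the $y_t$ be drawn independently from $\nu$. If $f_1,\dots,f_m\colon\F_p^n\to\C$ are bounded by $1$ and
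\[\Bigl|\E_{x,y}\prod_{i=1}^m f_i(L_i(x,y))\Bigr|\ge\delta,\]
then for each $i$ there are a polynomial $P\colon\F_p^n\to\F_p$ of degree at most $m-2$ and a real function $g$ of level at most $K$ with $\norm g_2\le1$ such that $\abs{\E_x f_i(x)e(-P(x))g(x)}\ge c$.
\end{thm}

\begin{rem}
For $k$-term progressions the interval $\{0,\dots,k-1\}$ is as small as possible: Theorem \ref{thm-inverse} fails for every difference set of size less than $k$ (Remark \ref{rem-sharp}). Our results therefore stop short of the case $D=\{0,1\}$, which to our knowledge remains open for $k\ge4$. Unlike \cite{TZ22}, we also require translation invariance and $m\le p$. The proofs of Theorems \ref{thm-test} and \ref{thm-ap}(i) use compactness and give no bounds.
\end{rem}

\subsection{Arithmetic removal lemmas and property testing}

Testability of a pattern-freeness property amounts to an induced removal lemma: a coloring with few forbidden patterns can be changed in a few places so that it has none. For graphs this was proved by Alon, Fischer, Krivelevich, and Szegedy \cite{AFKS00}, and extended to infinite families by Alon and Shapira \cite{AS08}.

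In $\F_p^n$, the non-induced removal lemma follows from hypergraph removal \cite{KSV12,Sha10}. The induced version was proved for complexity $1$ patterns over $\F_2$ by Bhattacharyya, Grigorescu, and Shapira \cite{BGS15}, for translation-invariant patterns of bounded complexity by Bhattacharyya, Fischer, Hatami, Hatami, and Lovett \cite{BFHHL13} (building on \cite{BFL13}), and in general by Tidor and Zhao \cite{TZ22}. All of these results have $D=\F_p$. Friedgut and Regev \cite{FR18} proved a removal lemma for product graphs, which is the corresponding problem for two points.

\subsection{Restricted differences}

The density Hales--Jewett theorem \cite{FK91} shows that a dense subset of $\F_p^n$ contains a progression with difference in $\{0,1\}^n$, but the bounds known from this route are of Ackermann type \cite{Pol12}. It also does not give a positive proportion of the progressions. H\k{a}z{\l}a, Holenstein, and Mossel \cite{HHM18} studied this counting problem for general product distributions. Their theorem needs a correlation hypothesis that progressions do not satisfy.

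For three terms, Bhangale, Khot, and Minzer \cite{BKM24} obtained the density bound $O((\log\log\log n)^{-c})$ when $D=\{0,1,2\}$, using their inverse theorem for three-wise correlations \cite{BKM4}. Bhangale, Khot, Liu, and Minzer then treated $D=\{0,1\}$ \cite{BKLM6}, and recently proved a counting lemma for $D=\{0,1,2\}$ \cite{BKLM26}. For four or more points they have an inverse theorem for distributions with no abelian embedding \cite{BKLM7}, and restricted polynomial progressions of this type are treated in \cite{BFKLS26}. Arithmetic progressions do have abelian embeddings, and polynomial phases of higher degree affect their count. See \cite{Min26} for a survey. We know of no earlier inverse theorem, counting lemma, or removal lemma for restricted progressions of length at least four.

\subsection{Our contributions}

\subsubsection{From local to global uniformity}

The cube inside $D$ lets us apply the Cauchy--Schwarz inequality on a random set $S$ of coordinates. This controls the pattern count by the Gowers norm along $S$, which is already enough for Theorem \ref{thm-ap}(ii). For the other results we need one polynomial on the whole space, in place of a different one on each restriction.

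We first use hypercontractivity to enlarge all but one of the directions of differentiation to the whole space. (Small-set expansion plays a related role in the restriction inverse theorem of \cite{BKM4}.) The last direction cannot be enlarged, so the large frequencies of a derivative of $f$ are determined only up to errors of bounded weight. We choose the frequency so that these errors can be pushed into any one block of a random partition. It then becomes exact on the complement of each block. There we apply the method of Gowers \cite{Gow01}, Green and Tao \cite{GT08}, and Gowers and Mili\'cevi\'c \cite{GM20}, and the results fit together.

\subsubsection{Removal in the presence of Gaussians}

The inverse theorem produces three kinds of structure: polynomials, single coordinates, and functions of bounded level and small influences. The last kind behaves like a function of Gaussian variables. We show that it is independent of the polynomials, as in the mixed invariance principle of \cite{BKM5} for linear phases. Richness makes the Gaussian covariance nondegenerate, so this structure can change a pattern count but cannot make it vanish. We may therefore ignore it when recoloring, and finish by selecting subatoms as in \cite{AFKS00,BFL13}.

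\section{Colored patterns and the removal lemma}

From now on $p$ is a prime, $2\le m\le p$, and $\nu$ is a probability distribution on $\F_p$ whose support $D$ is $m$-rich. We write $V=\F_p^n$.

\begin{defn}
An \textbf{affine system} is a list $\bm L=(L_1,\dots,L_m)$ of distinct forms
\[L_i(x,y)=x+\sum_{t=1}^\ell c_{it}y_t,\qquad c_{it}\in\F_p.\]
For $f_1,\dots,f_m\colon V\to\C$, put $\Lambda_{\bm L}(f_1,\dots,f_m):=\E_{x,y}\prod_if_i(L_i(x,y))$, where $x\in V$ is uniform and the coordinates of $y_1,\dots,y_\ell$ are drawn independently from $\nu$.
\end{defn}

\begin{defn}
A \textbf{colored pattern} is a pair $H=(\bm L,\psi)$ of an affine system and a map $\psi\colon[m]\to[R]$. An \textbf{$H$-instance} in $f\colon V\to[R]$ is a pair $(x,y)\in V\times(D^n)^\ell$ with $f(L_i(x,y))=\psi(i)$ for all $i$. The \textbf{$H$-density} of $f$ is $\Lambda_{\bm L}(1_{f=\psi(1)},\dots,1_{f=\psi(m)})$.
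\end{defn}

A pattern with fewer than $m$ forms can be included by adding forms $x+y_t$ in new variables and coloring them in all possible ways.

\begin{thm}[Main removal lemma]\label{thm-removal}
Let $\cH$ be a possibly infinite set of colored patterns. For every $\epsilon>0$ there are a finite set $\cH_\epsilon\subseteq\cH$ and $\delta>0$ with the following property. If $f\colon\F_p^n\to[R]$ has $H$-density at most $\delta$ for all $H\in\cH_\epsilon$, then $f$ can be changed on at most an $\epsilon$-fraction of $\F_p^n$ so that it has no $H$-instance for any $H\in\cH$.
\end{thm}

The conclusion includes degenerate instances, such as those with $y=0$.

\section{Preliminaries}

\subsection{Box norms}

A function is \emph{$1$-bounded} if its absolute value is at most $1$. Put $\Delta_hf(x)=f(x+h)\overline{f(x)}$ and $\hat f(\xi)=\E_xf(x)e(-\xi\cdot x)$, so that
\begin{equation}\label{eq-spec}
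\E_x\Delta_hf(x)=\sum_\xi|\hat f(\xi)|^2e(\xi\cdot h).
\end{equation}
For subspaces $W_1,\dots,W_s\le V$, define
\[[f]_{W_1,\dots,W_s}:=\E_{x\in V}\E_{h_1\in W_1,\dots,h_s\in W_s}\Delta_{h_1}\cdots\Delta_{h_s}f(x).\]
Thus $[f]_{V,\dots,V}=\norm f_{U^s}^{2^s}$. By \eqref{eq-spec} this quantity is nonnegative, and it can only increase when some $W_i$ is replaced by a subspace of itself.

For $S\subseteq[n]$, let $V_S$ be the space of vectors supported in $S$. We write $S\sim\alpha$ when $S$ contains each element of $[n]$ independently with probability $\alpha$. Our two measures of uniformity, each with $s$ subscripts on the right, are
\[U_{s,\alpha}(f):=\E_{S\sim\alpha}[f]_{V_S,\dots,V_S},\qquad M_{s,\alpha}(f):=\E_{S\sim\alpha}[f]_{V,\dots,V,V_S}.\]
Writing $|\xi|$ for the number of nonzero coordinates of $\xi$, we have
\begin{equation}\label{eq-M1}
U_{1,\alpha}(f)=M_{1,\alpha}(f)=\sum_\xi(1-\alpha)^{|\xi|}|\hat f(\xi)|^2.
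\end{equation}

We often use the standard \emph{box Cauchy--Schwarz inequality}. If $w_1,\dots,w_s$ are independent random variables and each $b_j$ is a $1$-bounded function that does not depend on $w_j$, then
\begin{equation}\label{eq-box}
\Bigl|\E_wF(w)\prod_{j=1}^sb_j(w)\Bigr|^{2^s}\le\E_{w^0,w^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}F(w_1^{\omega_1},\dots,w_s^{\omega_s}),
\end{equation}
where $w^0,w^1$ are independent copies of $w$ and $\mathcal C$ is complex conjugation.

\subsection{Level, influence, and hypercontractivity}

The \emph{influence} of coordinate $q$ on $g$ is $\Inf_q(g)=\sum_{\xi_q\ne0}|\hat g(\xi)|^2$. If $g$ has level at most $K$, then $\sum_q\Inf_q(g)\le K\norm g_2^2$. We need the following two forms of hypercontractivity \cite[Chapter 10]{OD14}.

\begin{thm}\label{thm-hyper}
For $0<\alpha<1$ there is $u=u(p,\alpha)\in(1,2)$ such that $\sum_\xi(1-\alpha)^{|\xi|}|\hat g(\xi)|^2\le\norm g_u^2$ for all $g\colon\F_p^n\to\R$. If $g$ has level at most $K$, then $\norm g_4\le C(p,K)\norm g_2$.
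\end{thm}

In the next statement, a polynomial in vectors $X_1,\dots,X_n$ is \emph{multilinear} if each monomial uses at most one entry of each vector.

\begin{thm}[Invariance principle \cite{Mos10,IM12}]\label{thm-invariance}
Let $X$ be a finitely supported random vector with mean zero and positive definite covariance. Let $X_1,\dots,X_n$ be independent copies of $X$, and let $\Gamma_1,\dots,\Gamma_n$ be independent centered Gaussian vectors with the same covariance. For all $K,r,\eta$ there is $\tau>0$, independent of $n$, such that the following holds. Let $Q$ be an $r$-tuple of multilinear polynomials of degree at most $K$. Suppose that the squares of the coefficients sum to at most $K$, and that for each $q$ the squares of the coefficients of the monomials involving $X_q$ sum to at most $\tau$. Then
\[\abs{\E\,G(Q(X_1,\dots,X_n))-\E\,G(Q(\Gamma_1,\dots,\Gamma_n))}\le\eta\]
for every $K$-Lipschitz $G\colon\R^r\to[0,1]$.
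\end{thm}

\begin{thm}[Borell \cite{Bor85}]\label{thm-borell}
For $0\le\rho<1$ and $a,b>0$ there is $c>0$ such that the following holds in every dimension. If $\Gamma,\Gamma'$ are $\rho$-correlated standard Gaussian vectors and $A,B$ have Gaussian measure at least $a,b$, then $\Pr(\Gamma\in A,\Gamma'\in B)\ge c$.
\end{thm}

\subsection{Multilinear forms}

The \emph{bias} of a multilinear form $\beta\colon V^d\to\F_p$ is $\E_we(\beta(w))$. For $d\geq2$, its \emph{partition rank} is the least number of terms in a decomposition $\beta=\sum_j\beta_j\beta_j'$, where $\beta_j$ and $\beta_j'$ are multilinear forms in complementary nonempty sets of the $d$ variables.

\begin{thm}[\cite{Jan20,Mil19}]\label{thm-rank}
If $d\ge2$ and $\bias\beta\ge\delta$, then the partition rank of $\beta$ is at most $C(p,d,\delta)$.
\end{thm}

If $P$ is a polynomial of degree at most $d<p$, we write $\partial P(h_1,\dots,h_d)$ for its $d$-fold additive derivative. This is a symmetric multilinear form, and $P(x)=\partial P(x,\dots,x)/d!$ when $P$ is homogeneous of degree $d$. Conversely, every symmetric $d$-linear form arises in this way.

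A map is \emph{multiaffine} if it is affine in each variable separately. Part (i) below is the usual consequence of the Balog--Szemer\'edi--Gowers and Freiman--Ruzsa theorems (see \cite{Gow01,GT08}). Part (ii) is the main theorem of \cite{GM20}.

\begin{thm}\label{thm-freiman}
For all $d$ and $\delta>0$ there is $c=c(p,d,\delta)>0$ such that the following hold for every finite-dimensional $\F_p$-vector space $W$.
\begin{enumerate}[(i)]
\item Let $\Omega\subseteq V$ and $\phi\colon\Omega\to W$. If at least $\delta|V|^3$ quadruples in $\Omega$ satisfy $h_1+h_2=h_3+h_4$ and $\phi(h_1)+\phi(h_2)=\phi(h_3)+\phi(h_4)$, then $\phi$ agrees with an affine map at $c|V|$ or more points of $\Omega$.
\item Let $\Omega\subseteq V^d$ have density at least $\delta$ and let $\phi\colon\Omega\to W$. If $\phi$ is the restriction of an affine map whenever all variables but one are fixed, then $\phi$ agrees with a multiaffine map at $c|V|^d$ or more points of $\Omega$.
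\end{enumerate}
\end{thm}

\subsection{Sampling through the cube}\label{sec-sampling}

Let $a_0,\dots,a_{m-1}$ be as in Definition \ref{def-rich}, and let $\nu_0$ be the law of $a_0+\sum_j\varepsilon_ja_j$ for uniformly random bits $\varepsilon_j$. Since $\nu_0$ is supported in $D$, we have $\nu\ge\gamma\nu_0$ for some $\gamma\in(0,1)$.

For any $0<\sigma\le\gamma^\ell$ we can therefore sample $y_1,\dots,y_\ell$ as follows. Choose $S_0\sim\sigma$. Outside $S_0$, draw the $\ell$ entries at each coordinate from $(\nu^{\otimes\ell}-\sigma\nu_0^{\otimes\ell})/(1-\sigma)$. On $S_0$, set
\begin{equation}\label{eq-bits}
y_t=a_0\bm1+\sum_{j=1}^{m-1}a_j\varepsilon_{t,j},
\end{equation}
where the vectors $\varepsilon_{t,j}\in\{0,1\}^{S_0}$ are uniform and independent.

\section{The inverse theorem}

\subsection{Control by local Gowers norms}

Put $\theta=\sin^2(\pi/p)$.

\begin{lemma}\label{lem-smooth}
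Let $b_1,\dots,b_s\in\F_p$ be nonzero and let $S_0\sim\sigma$. Put $h_j=b_j(\varepsilon_j-\varepsilon_j')$, where all $\varepsilon_j,\varepsilon_j'\in\{0,1\}^{S_0}$ are uniform and independent. Then for every $f\colon V\to\C$,
\[\E_{S_0}\E_{x,h}\Delta_{h_1}\cdots\Delta_{h_s}f(x)\le U_{s,\sigma\theta^s}(f).\]
\end{lemma}

\begin{proof}
Fix $S_0$ and $h_2,\dots,h_s$, and let $G=\Delta_{h_2}\cdots\Delta_{h_s}f$. By \eqref{eq-spec},
\[\E_{x,h_1}\Delta_{h_1}G(x)=\sum_\xi|\hat G(\xi)|^2\prod_{q\in S_0}\cos^2(\pi b_1\xi_q/p)\le\sum_\xi|\hat G(\xi)|^2(1-\theta)^{|\supp\xi\cap S_0|}.\]
The right side is $\E_{S_1}[G]_{V_{S_1}}$, where $S_1$ keeps each element of $S_0$ with probability $\theta$. Treating the other variables in the same way bounds the original average by $\E[f]_{V_{S_1},\dots,V_{S_s}}$. Now replace each $S_j$ by $S_1\cap\dots\cap S_s$.
\end{proof}

\begin{lemma}\label{lem-vn}
There is $\alpha=\alpha(p,\nu,\bm L)\in(0,1)$ such that $\abs{\Lambda_{\bm L}(f_1,\dots,f_m)}^{2^{m-1}}\le U_{m-1,\alpha}(f_i)$ for all $1$-bounded $f_1,\dots,f_m$ and all $i$.
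\end{lemma}

\begin{proof}
By symmetry take $i=m$. For each $j<m$ choose $t_j$ with $c_{jt_j}\ne c_{mt_j}$. Sample $y$ as in Section \ref{sec-sampling} with $\sigma=\gamma^\ell$, and condition on everything except $x$ and the vectors $w_j:=\varepsilon_{t_j,j}$. Substitute $x-\sum_jc_{jt_j}a_jw_j$ for $x$. Then $L_j$ does not depend on $w_j$ for $j<m$, while
\[L_m=x+\text{const}+\sum_jb_jw_j,\qquad b_j=(c_{mt_j}-c_{jt_j})a_j\ne0.\]
Apply \eqref{eq-box} for each $x$, then average using H\"older's inequality, and apply Lemma \ref{lem-smooth}.
\end{proof}

\subsection{Enlarging the directions}

\begin{lemma}\label{lem-upgrade}
For $0<\alpha<1$ there is $\kappa=\kappa(p,\alpha)\in(0,1)$ such that for every $1$-bounded $g$ and every $A\subseteq[n]$,
\[\E_{S\sim\alpha}[g]_{V_A,V_{A\cup S}}\le\bigl([g]_{V_A,V}\bigr)^\kappa.\]
\end{lemma}

\begin{proof}
Write points as $(w,z)\in V_A\times V_{[n]\setminus A}$. For $\xi\in V_A$ let
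\[F_\xi(z)=\abs{\E_wg(w,z)e(-\xi\cdot w)}^2,\qquad m_\xi=\E_zF_\xi(z).\]
Then $0\le F_\xi\le1$ and $\sum_\xi m_\xi\le1$. For every $S$, Parseval's identity gives
\[[g]_{V_A,V_{A\cup S}}=\E_z\E_{h\in V_{S\setminus A}}\E_{w'\in V_A}\abs{\E_wg(w+w',z+h)\overline{g(w,z)}}^2=\sum_\xi\E_z\E_{h\in V_{S\setminus A}}F_\xi(z)F_\xi(z+h).\]
Taking $S=[n]$ shows that $[g]_{V_A,V}=\sum_\xi m_\xi^2$. On the other hand, by \eqref{eq-M1} and Theorem \ref{thm-hyper}, the average over $S\sim\alpha$ is at most
\[\sum_\xi\norm{F_\xi}_u^2\le\sum_\xi m_\xi^{2/u}.\]
Write $2/u=1+\kappa$. H\"older's inequality bounds the last sum by $(\sum_\xi m_\xi^2)^\kappa(\sum_\xi m_\xi)^{1-\kappa}$.
\end{proof}

\begin{prop}\label{prop-upgrade}
For $s\ge1$ and $0<\alpha<1$ there are $\alpha'\in(0,1)$ and $\kappa>0$, depending only on $p,s,\alpha$, such that $U_{s,\alpha}(f)\le M_{s,\alpha'}(f)^\kappa$ for all $1$-bounded $f$.
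\end{prop}

\begin{proof}
Let $N_j(\alpha)$ be the average over $S\sim\alpha$ of $[f]$ taken with $j$ subscripts $V$ and $s-j$ subscripts $V_S$. Thus $N_0(\alpha)=U_{s,\alpha}(f)$ and $N_{s-1}(\alpha)=M_{s,\alpha}(f)$.

Let $j\le s-2$. Write $S=A\cup S'$, where $A,S'\sim\alpha_1$ are independent and $(1-\alpha_1)^2=1-\alpha$. Replace all but one of the subscripts $V_S$ by $V_A$, which does not decrease the average. Fix $A$, and fix all the shifts except one that ranges over $V_A$ and the one that ranges over $V_{A\cup S'}$. Apply Lemma \ref{lem-upgrade} to the derivative of $f$ along the fixed shifts. By Jensen's inequality, $N_j(\alpha)\le N_{j+1}(\alpha_1)^{\kappa(p,\alpha_1)}$. Repeat this $s-1$ times.
\end{proof}

\subsection{Finding the polynomial}

The next lemma is a variant of the familiar passage to the kernel of a spread family. A \emph{random $r$-partition} puts each element of $[n]$ in one of $B_1,\dots,B_r$, uniformly and independently. Balls are taken in the Hamming metric.

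\begin{lemma}\label{lem-spread}
For $r,K\ge1$ there is $c=c(p,r,K)>0$ such that the following holds. Let $\mu$ be a measure on $V$ that gives mass at least $\delta>0$ to some ball of radius $K$. Then there is $\phi\in V$ such that the ball of radius $K$ about $\phi$ has mass at least $c\delta$, and such that a random $r$-partition satisfies, with probability at least $1/2$,
\[\mu\{\xi:\supp(\xi-\phi)\subseteq B_j\}\ge c\delta\qquad\text{for all }j\in[r].\]
\end{lemma}

\begin{proof}
Put $\eta=1/(8Kr^{2K+1})$. Start with the given ball $X$ and its center $\phi$. Suppose that for some $q$, the points of $X$ with $\xi_q\ne\phi_q$ have mass at least $\eta\mu(X)$. Change $\phi_q$ to the most popular value of $\xi_q$ among these points, and keep only the points of $X$ with that value. The largest distance from $\phi$ to a point of $X$ drops by at least $1$, so this happens at most $K$ times. At the end $\mu(X)\ge(\eta/p)^K\delta$, and no such $q$ exists.

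Let $\xi,\xi'$ be independent samples from $\mu$ conditioned on $X$. The supports of $\xi-\phi$ and $\xi'-\phi$ meet with probability at most $K\eta$. So the random variable $Z_j=\Pr_\xi(\supp(\xi-\phi)\subseteq B_j)$ has mean at least $r^{-K}$ and variance at most $K\eta$. By Chebyshev's inequality, $Z_j<r^{-K}/2$ with probability at most $1/(2r)$.
\end{proof}

\begin{prop}\label{prop-lower}
Let $2\le s\le p$ and $\alpha,\delta\in(0,1)$. If $f$ is $1$-bounded and $M_{s,\alpha}(f)\ge\delta$, then there is a polynomial $P$ of degree at most $s-1$ with $M_{s-1,1/2}(fe(-P))\ge c(p,s,\alpha,\delta)>0$.
\end{prop}

\begin{proof}
In this proof, $c>0$ denotes a constant that depends only on $p,s,\alpha,\delta$ and may change from line to line. A set is \emph{dense} if its density is at least such a constant, and \emph{bounded} refers to the same parameters.

\textbf{Choosing frequencies.}
For $h=(h_1,\dots,h_{s-2})\in V^{s-2}$, put $f_h=\Delta_{h_1}\cdots\Delta_{h_{s-2}}f$ and $\mu_h(\xi)=|\widehat{f_h}(\xi)|^2$. This measure has total mass at most $1$. By \eqref{eq-spec},
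\[M_{s,\alpha}(f)=\E_h\sum_{\xi,\xi'}\mu_h(\xi)\mu_h(\xi')(1-\alpha)^{|\xi-\xi'|}.\]
Choose $K\geq1$ with $(1-\alpha)^K\le\delta/2$. For at least a $\delta/4$-fraction of all $h$, some ball of radius $K$ has $\mu_h$-mass at least $\delta/4$. If $s=2$, let $\phi$ be the center of this ball. Then $P(x)=\phi\cdot x$ works by \eqref{eq-M1}. So assume that $s\ge3$.

Apply Lemma \ref{lem-spread} with $r=s$ to each such $h$, and fix a partition that is good for at least half of them. Put $T_j=[n]\setminus B_j$. We obtain a dense set $\Omega\subseteq V^{s-2}$ and a map $\phi\colon\Omega\to V$ such that for all $h\in\Omega$,
\begin{align}
\mu_h\{\xi:|\xi-\phi(h)|\le K\}&\ge c,\label{eq-ball}\\
\mu_h\{\xi:\xi=\phi(h)\text{ on }T_j\}&\ge c\qquad\text{for all }j\in[s].\label{eq-coset}
\end{align}
By \eqref{eq-spec}, the left side of \eqref{eq-coset} equals $\E_{u\in V_{T_j}}\E_x\Delta_uf_h(x)e(-\phi(h)\cdot u)$.

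\textbf{Making them multiaffine.}
Let $T=T_1$. Fix $h_2,\dots,h_{s-2}$ so that $\Omega_0=\{h_1:h\in\Omega\}$ is dense, put $g=\Delta_{h_2}\cdots\Delta_{h_{s-2}}f$, and regard $\phi$ as a function of $h_1$. For $u\in V_T$ let $k_u(h_1)=1_{\Omega_0}(h_1)e(-\phi(h_1)\cdot u)$. By \eqref{eq-coset} and \eqref{eq-spec},
\[c\le\E_{u\in V_T}\E_{h_1}k_u(h_1)\E_x\Delta_{h_1}\Delta_ug(x)\le\E_{u\in V_T}\max_\xi|\widehat{k_u}(\xi)|\le\bigl(\E_{u\in V_T}\norm{k_u}_{U^2}^4\bigr)^{1/4}.\]
The last average is $|V|^{-3}$ times the number of additive quadruples in $\Omega_0$ that $\phi|_T$ respects. By Theorem \ref{thm-freiman}(i), $\phi|_T$ is affine on a dense subset of $\Omega_0$.

Do this for every such choice of $h_2,\dots,h_{s-2}$, discard the remaining points of $\Omega$, and repeat in each of the other variables. Conditions \eqref{eq-ball} and \eqref{eq-coset} pass to subsets. Theorem \ref{thm-freiman}(ii) now gives a dense subset of $\Omega$ on which $\phi|_{T_1}$ agrees with a multiaffine map. Repeat the argument on this subset with $T=T_2$.

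As $T_1\cup T_2=[n]$, there is a multiaffine map $\Phi\colon V^{s-2}\to V$ that agrees with $\phi$ on a dense subset of $\Omega$. The other $h$ contribute nonnegative terms below, so
\begin{align}
\E_{S\sim1/2}\E_{h}\E_{u\in V_S}\E_x\Delta_uf_h(x)e(-\Phi(h)\cdot u)&=\E_h\sum_\xi\mu_h(\xi)2^{-|\xi-\Phi(h)|}\ge c,\label{eq-noisy}\\
\E_h\E_{u\in V_{T_j}}\E_x\Delta_uf_h(x)e(-\Phi(h)\cdot u)&\ge c\qquad\text{for all }j\in[s].\label{eq-exact}
\end{align}
Let $\beta\colon V^{s-1}\to\F_p$ be the multilinear part of $\Phi(h)\cdot u$. The difference between the two is a sum of terms that each omit some $h_i$.

\textbf{Symmetry.}
Fix $j$ and put $W=V_{T_j}$. In \eqref{eq-exact}, write $h_i=h_i^0+w_i$ with $w_i\in W$, and write $u=w_{s-1}$. Fixing suitable $x$ and $h^0$, we find a $1$-bounded function $F$ on $W$ such that
\[\Bigl|\E_{w\in W^{s-1}}F(w_1+\dots+w_{s-1})e(-\beta(w))\prod_ib_i(w)\Bigr|\ge c,\]
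where each $b_i$ is $1$-bounded and does not depend on $w_i$. By \eqref{eq-box},
\begin{equation}\label{eq-twisted}
\abs{\E_{x\in W}\E_{w\in W^{s-1}}\Delta_{w_1}\cdots\Delta_{w_{s-1}}F(x)\,e(-\beta(w))}\ge c.
\end{equation}

We now use the symmetry argument of \cite{GT08}. For a bilinear form $B$ and $1$-bounded $b,b',b''$, we claim that
\begin{equation}\label{eq-sym}
\abs{\E_{u,v}b(u)b'(v)b''(u+v)e(B(u,v))}^8\le\E_{v,v'}e(B(v,v')-B(v',v)).
\end{equation}
Indeed, apply Cauchy--Schwarz in $u$, which duplicates $v$ as $v,v'$, and substitute $u=z-v-v'$. Apart from $e(B(v,v')-B(v',v))$, every factor then depends only on $(z,v)$ or only on $(z,v')$. Two more applications of Cauchy--Schwarz give \eqref{eq-sym}.

Let $\tau$ transpose two of the $s-1$ variables. Fix $x$ and the other variables in \eqref{eq-twisted}, apply \eqref{eq-sym}, and average. This shows that $\beta-\beta\circ\tau$ has bias at least $c$ on $W^{s-1}$. By Theorem \ref{thm-rank}, its restriction to $V_{T_j}^{s-1}$ has bounded partition rank. This holds for every $j$.

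Expand $\beta-\beta\circ\tau$ by splitting each variable according to $V=V_{B_1}\oplus\dots\oplus V_{B_s}$. Each of the $s^{s-1}$ terms involves at most $s-1$ blocks, so it comes from the restriction to some $V_{T_j}^{s-1}$. Hence $\beta-\beta\circ\tau$ has bounded partition rank on $V^{s-1}$. Since $s-1<p$, we can average $\beta$ over all permutations of its variables. We obtain a polynomial $P$ of degree at most $s-1$ such that $\partial P-\beta$ has bounded partition rank.

\textbf{Removing the polynomial.}
Put $f'=fe(-P)$. Then \eqref{eq-noisy} becomes
\[\E_{S\sim1/2}\E_h\E_{u\in V_S}\E_x\Delta_uf'_h(x)\,e\bigl(\partial P(h,u)-\Phi(h)\cdot u\bigr)\ge c.\]
For each product $\beta_j\beta_j'$ in a partition rank decomposition of $\partial P-\beta$, expand $e(\beta_j\beta_j')$ as a Fourier series in the pair $(\beta_j,\beta_j')\in\F_p^2$. This writes the phase above as a linear combination, with boundedly many $1$-bounded coefficients, of products of $1$-bounded functions that each omit one of $h_1,\dots,h_{s-2},u$.

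In $\Delta_uf'_h(x)$, every factor except $f'(x+h_1+\dots+h_{s-2}+u)$ also omits one of these variables. Apply \eqref{eq-box} for fixed $S$ and $x$, and then H\"older's inequality. We get $\E_{S\sim1/2}[f']_{V,\dots,V,V_S}\ge c$ with $s-1$ subscripts, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inverse}]
Lemma \ref{lem-vn} and Proposition \ref{prop-upgrade} bound $M_{m-1,\alpha}(f_i)$ from below, for some $\alpha\in(0,1)$ independent of $n$. Applying Proposition \ref{prop-lower} $m-2$ times gives a polynomial $P$ of degree at most $m-2$ with $M_{1,\alpha'}(f_ie(-P))\ge c'$, where $\alpha'\in\{\alpha,1/2\}$. By \eqref{eq-M1}, for a suitable $K$ the part of $f_ie(-P)$ of level at most $K$ has squared norm at least $c'/2$. Take $g$ to be its real part or its imaginary part, whichever has the larger norm.
\end{proof}

\begin{rem}\label{rem-sharp}
Consider $k$-term progressions with differences in a nonempty set $D'$ of size less than $k\le p$. Let $\sum_{i=0}^{k-1}\lambda_iz^i$ be a monic polynomial that vanishes at $e(d)$ for all $d\in D'$, and put $\varphi_i(x)=\operatorname{Re}(\lambda_ie(x))$. Then $\sum_i\varphi_i(x+id)=0$ for all $x\in\F_p$ and $d\in D'$. So the functions $f_i(x)=\prod_q\exp(\sqrt{-1}\,t\varphi_i(x_q))$ have progression count $1$ for every real $t$.

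For small fixed $t>0$, the one-variable factor of $f_{k-1}$ is not a constant times a polynomial phase. Hence $U_{k-1,\alpha}(f_{k-1})$ decays exponentially in $n$ for every $\alpha>0$. A function $g$ of bounded level is close to its average over the coordinates in $S\sim\alpha$ when $\alpha$ is small, so correlation with $e(P)g$ would bound $U_{k-1,\alpha}(f_{k-1})$ from below. Thus Theorem \ref{thm-inverse} fails for $D'$.
\end{rem}

\section{Equidistribution and counting}

\subsection{Functions of small influence}

The following argument is of the type used in \cite{Mos10,HHM18}. The point is that $\Psi$ does not depend on $K$ or $r$.

\begin{lemma}\label{lem-hit}
For every affine system $\bm L$ there is a continuous function $\Psi\colon[0,1]\to[0,1]$, positive on $(0,1]$, with the following property. For all $K,r$ and $\eta>0$ there is $\tau>0$ such that
\[\Lambda_{\bm L}(F_1,\dots,F_m)\ge\Psi(\min_i\E F_i)-\eta\]
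whenever each $F_i$ is a $K$-Lipschitz $[0,1]$-valued function of $r$ real functions on $V$ that have level at most $K$, norm at most $K$, and all influences at most $\tau$.
\end{lemma}

\begin{proof}
Fix an orthonormal basis of the real functions on $\F_p$ with mean zero. Take $n=1$, and let $X\in(\R^{p-1})^m$ list the values of the basis at $L_1(x,y),\dots,L_m(x,y)$. Each $L_i(x,y)$ is uniform, so the diagonal blocks of the covariance matrix $\Sigma$ of $X$ are identity matrices.

We claim that $\Sigma$ is positive definite. Suppose that $\sum_i\varphi_i(L_i(x,y))=0$ for all $x\in\F_p$ and $y\in D^\ell$, where each $\varphi_i$ has mean zero. Make the substitution from the proof of Lemma \ref{lem-vn}, and take the alternating sum over the bits $w_1,\dots,w_{m-1}$. This shows that the iterated difference of $\varphi_m$ with steps $b_1,\dots,b_{m-1}$ vanishes. These steps are nonzero, so the Fourier transform gives $\varphi_m=0$. The same holds for every $\varphi_i$.

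A function of level at most $K$, evaluated at $L_i(x,y)$, is a multilinear polynomial of degree at most $K$ in the $i$th blocks of $n$ independent copies of $X$. By Theorem \ref{thm-invariance}, it is therefore enough to find $\Psi$ such that
\[\E\prod_i\tilde F_i(\Gamma^i)\ge\Psi(\min_i\E\tilde F_i)\]
for all measurable $[0,1]$-valued $\tilde F_i$. Here $(\Gamma^1,\dots,\Gamma^m)$ consists of $n$ independent centered Gaussian vectors with covariance $\Sigma$, sorted by block.

Choose $0<\rho<1$ such that $\Sigma-(1-\rho^2)I$ is positive semidefinite. Then $\Gamma^i=\rho\tilde\Gamma^i+\sqrt{1-\rho^2}N^i$, where each $\tilde\Gamma^i$ is standard Gaussian, and the $N^i$ are standard Gaussians independent of each other and of all the $\tilde\Gamma^i$. So the left side equals $\E\prod_iG_i(\tilde\Gamma^i)$, where $G_i(\tilde\Gamma^i)=\E(\tilde F_i(\Gamma^i)\mid\tilde\Gamma^i)$.

Suppose that $\E\tilde F_i\ge a>0$ for all $i$. Then $\{\tilde F_i\ge a/2\}$ has measure at least $a/2$. If $\{G_i<t\}$ has measure at least $1/(2m)$, then Theorem \ref{thm-borell} gives
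\[t\ge\E\,\tilde F_i(\Gamma^i)1_{G_i(\tilde\Gamma^i)<t}\ge c(a,m,\rho)>0.\]
Thus for a smaller $t=t(a)>0$, all $G_i(\tilde\Gamma^i)$ are at least $t$ with probability at least $1/2$, and the expectation is at least $t(a)^m/2$. We may take $t(a)$ nondecreasing and put $\Psi(a)=\int_0^at(b)^m\,db/2$.
\end{proof}

\subsection{The limit factor}\label{sec-limit}

Let $f_N\colon V_N\to[R]$ be a sequence of colorings, where $V_N=\F_p^{n_N}$. We pass to the ultraproduct along a nonprincipal ultrafilter, with its Loeb measure, as in \cite{ES12}. All limits in $N$ are taken along this ultrafilter, and $f$ denotes the limit coloring.

For each system $\bm L$ we also form the ultraproduct of the probability spaces of pairs $(x,y)$. The maps $L_i$ preserve measure. So $\Lambda_{\bm L}$ extends to bounded measurable functions, and on $1$-bounded functions it is $1$-Lipschitz in each argument for the $L^1$ norm.

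We use three kinds of limit functions.
\begin{itemize}
\item A \emph{coordinate} is the limit of maps $x\mapsto x_{q_N}$.
\item A \emph{polynomial} is the limit of polynomials $V_N\to\F_p$ of degree at most $m-2$.
\item A \emph{low-level function} is the limit of real functions whose levels and $L^2$ norms are bounded independently of $N$. Their $L^4$ norms are then bounded too, by Theorem \ref{thm-hyper}.
\end{itemize}
Every coordinate is a function of finitely many low-level functions. Let $\cZ$ be the $\sigma$-algebra generated by all polynomials and low-level functions, and put $u_c=\E(1_{f=c}\mid\cZ)$ for $c\in[R]$. Then for every colored pattern $(\bm L,\psi)$,
\begin{equation}\label{eq-char}
\Lambda_{\bm L}(1_{f=\psi(1)},\dots,1_{f=\psi(m)})=\Lambda_{\bm L}(u_{\psi(1)},\dots,u_{\psi(m)}).
\end{equation}
To see this, telescope, and represent each bounded measurable function as the limit of a bounded sequence. If a term with an argument $1_{f=c}-u_c$ were nonzero, Theorem \ref{thm-inverse} would give a polynomial $P$ and a low-level function $g$ with $\E(1_{f=c}-u_c)e(-P)g\ne0$. (The $L^4$ bound justifies the passage to the limit.) This is impossible, because $e(-P)g$ is $\cZ$-measurable.

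Call a homogeneous polynomial $P$ of degree $d$ \emph{negligible} if $d=1$ and it has boundedly many nonzero coefficients, or if $d\ge2$ and $\partial P$ has bounded partition rank. In each degree $1\le d\le m-2$, the negligible polynomials form an $\F_p$-subspace. Fix a basis of a complementary subspace, and call its elements \emph{basic}.

A negligible polynomial is a function of finitely many coordinates if $d=1$, and of finitely many polynomials of lower degree if $d\ge2$. By induction on the degree, every polynomial is a function of finitely many basic polynomials and coordinates.

We can therefore choose low-level functions $g_1,g_2,\dots$ and a sequence $\zeta=(\zeta_1,\zeta_2,\dots)$ of distinct basic polynomials and coordinates such that:
\begin{enumerate}[(a)]
\item every $u_c$ is measurable with respect to $\zeta$ and $g_1,g_2,\dots$;
\item every coordinate whose limiting influence on some $g_j$ is positive occurs in $\zeta$.
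\end{enumerate}
Condition (b) adds only countably many terms, since the influences on each $g_j$ have bounded sum. If $\zeta$ is finite, then the arguments below apply with truncations of $\zeta$ understood to stop at its last term. For each $\zeta_j$ we fix representatives on the spaces $V_N$ that are coordinates, or homogeneous polynomials of the same degree as $\zeta_j$.

\begin{lemma}[Equidistribution]\label{lem-equi}
For each system $\bm L$ there are probability measures $\lambda_j$ on $\F_p^m$ with the following properties. Write $Z_j=(\zeta_j(L_i(x,y)))_{i\in[m]}$.
\begin{enumerate}[(i)]
\item In the limit, the $Z_j$ are independent and have laws $\lambda_j$. The family of those $Z_j$ for which $\zeta_j$ is a basic polynomial is independent of the values of all low-level functions at the points $L_i(x,y)$.
\item Each $\lambda_j$ has uniform marginals and gives positive mass to every constant vector.
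\item For every $N$ and every $(x,y)\in V_N\times(D^{n_N})^\ell$, the vector $Z_j$ has positive $\lambda_j$-mass.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\zeta_j$ is a coordinate, let $\lambda_j$ be the law of $(L_i(x,y))_i$ for $n=1$. Then (ii) holds because $0\in D$, and (iii) is clear. Distinct coordinates are independent.

Put $y_0=x$ and $c_{i0}=1$. If $\zeta_j$ is a basic polynomial of degree $d$, let $\lambda_j$ be uniform on the span $\Pi_d$ of the vectors
\[(c_{it_1}\cdots c_{it_d})_{i\in[m]},\qquad t_1,\dots,t_d\in\{0,\dots,\ell\}.\]
This span contains $(1,\dots,1)$, which gives (ii). Expanding $\partial\zeta_j(L_i,\dots,L_i)$ by multilinearity gives (iii).

For (i), consider a finite sum $Q(x,y)=\sum_jv_j\cdot Z_j$ over basic polynomials, with $v_j\in\F_p^m$. A term with $v_j\perp\Pi_{\deg\zeta_j}$ vanishes identically, and we delete all such terms. By Fourier inversion it is enough to prove the following. If some term remains, then $\E\,e(Q)W=0$ for every bounded Lipschitz function $W$ of the values of finitely many low-level functions at the points $L_i(x,y)$.

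Let $d$ be the largest degree among the remaining terms. For some $t_1,\dots,t_d$, the polynomial
\[P=\sum_{j:\deg\zeta_j=d}\Bigl(\sum_i(v_j)_i\,c_{it_1}\cdots c_{it_d}\Bigr)\zeta_j\]
is a nontrivial combination of basic polynomials, so it is not negligible. If we differentiate $Q$ by $h_k$ in the variable $y_{t_k}$ for each $k\in[d]$, the result is $\partial P(h_1,\dots,h_d)$.

Work in $V_N$, and sample $y$ as in Section \ref{sec-sampling} with a small $\sigma$. Let $\cF$ record $S_0$ and the values of $(x,y)$ outside $S_0$. Resampling $(x,y)$ given $\cF$ resamples each point $L_i(x,y)$ uniformly on $S_0$. This changes a function $g$ of level at most $K$ by at most $2\sigma K\norm g_2^2$ in mean square. Hence $\E\abs{W-\E(W\mid\cF)}\to0$ as $\sigma\to0$, uniformly in $N$. It remains to show that for each fixed $\sigma$,
\begin{equation}\label{eq-condbias}
\lim_N\E\abs{\E(e(Q)\mid\cF)}=0.
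\end{equation}

Since $x$ is uniform, on $S_0$ we may write it as a uniform vector plus $\sum_ka_k\varepsilon_{0,k}$, with new random vectors $\varepsilon_{0,k}\in\{0,1\}^{S_0}$. Recall \eqref{eq-bits} and that $d\le m-2$. Apply \eqref{eq-box} in the variables $\varepsilon_{t_1,1},\dots,\varepsilon_{t_d,d}$, followed by H\"older's inequality and Lemma \ref{lem-smooth}. This gives
\[\bigl(\E\abs{\E(e(Q)\mid\cF)}\bigr)^{2^d}\le U_{d,\sigma\theta^d}(e(P)).\]
By Proposition \ref{prop-upgrade}, it suffices to show that $M_{d,\alpha}(e(P))\to0$ for each fixed $\alpha\in(0,1)$. We have
\[M_{d,\alpha}(e(P))=\E_{h_1,\dots,h_{d-1}}(1-\alpha)^{|\partial P(h_1,\dots,h_{d-1},\cdot)|},\]
where the linear form in the exponent is identified with its vector of coefficients. For $d=1$ this tends to $0$, since $P$ is not negligible.

For $d\ge2$, fix $h_2,\dots,h_{d-1}$ and let $b$ be the rank of the linear map $h_1\mapsto\partial P(h_1,\dots,h_{d-1},\cdot)$. Some $b$ coordinates of the image are uniform and independent. So the average over $h_1$ is at most $(1-\alpha/2)^b=(p^{-b})^\kappa$, where $\kappa=\kappa(p,\alpha)\in(0,1]$. The average of $p^{-b}$ is $\bias\partial P$. Therefore $M_{d,\alpha}(e(P))\le(\bias\partial P)^\kappa$, which tends to $0$ by Theorem \ref{thm-rank}. This proves \eqref{eq-condbias}.
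\end{proof}

\subsection{The counting lemma}

By Lemma \ref{lem-equi}, $\zeta$ is a sequence of independent uniform elements of $\F_p$. Define measurable functions $\varphi_c$ on the space of such sequences by $\varphi_c(\zeta)=\E(1_{f=c}\mid\zeta)$. Let $\lambda=\bigotimes_j\lambda_j$, viewed as the law of an $m$-tuple of sequences $(z^1,\dots,z^m)$.

\begin{prop}\label{prop-count}
For every colored pattern $H=(\bm L,\psi)$, the limit of the $H$-density of $f_N$ is at least
\[\int\Psi\Bigl(\min_i\varphi_{\psi(i)}(z^i)\Bigr)\,d\lambda(z^1,\dots,z^m),\]
where $\Psi$ is given by Lemma \ref{lem-hit}.
\end{prop}

\begin{proof}
Fix $\eta>0$. By (a), for some $r$ we can approximate each $u_{\psi(i)}$ to within $\eta$ in $L^1$ by
\[G_i=G_i(\zeta_1,\dots,\zeta_r,g_1,\dots,g_r),\]
where $G_i$ takes values in $[0,1]$ and is Lipschitz in its last $r$ arguments. By \eqref{eq-char}, the limiting $H$-density is at least $\Lambda_{\bm L}(G_1,\dots,G_m)-m\eta$.

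Let $r'\ge r$, and let $J$ be the set of coordinates among $\zeta_1,\dots,\zeta_{r'}$. For $z\in\F_p^{r'}$, let $g_j^z$ be the function obtained from $g_j$ by giving the coordinates in $J$ the values listed in $z$. Put $F_{i,z}=G_i(z_1,\dots,z_r,g_1^z,\dots,g_r^z)$, a function of the coordinates outside $J$. For a sequence $z$ we use the same notation with its first $r'$ terms. Lemma \ref{lem-equi}(i) gives
\begin{gather*}
\Lambda_{\bm L}(G_1,\dots,G_m)=\int\lim_N\Lambda_{\bm L}(F_{1,z^1},\dots,F_{m,z^m})\,d\lambda,\\
\E\bigl(G_i\mid(\zeta_1,\dots,\zeta_{r'})=z\bigr)=\lim_N\E F_{i,z}.
\end{gather*}

We check that Lemma \ref{lem-hit} applies for most $z$. Restriction does not increase the level, and $\E_z\norm{g_j^z}_2^2=\norm{g_j}_2^2$. So there is $K$, independent of $r'$, that bounds the levels, the Lipschitz constants, and all the norms $\norm{g_j^z}_2$ with $j\le r$, except for an $\eta$-fraction of $z$. Let $\tau$ be given by Lemma \ref{lem-hit} for $K,r,\eta$.

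Write $g_{j,q}$ for $g_j$ minus its average over coordinate $q$. By Jensen's inequality and Theorem \ref{thm-hyper},
\[\E_z\sum_{q\notin J}\Inf_q(g_j^z)^2\le\sum_{q\notin J}\norm{g_{j,q}}_4^4\le C\sum_{q\notin J}\Inf_q(g_j)^2\le C'\max_{q\notin J}\Inf_q(g_j),\]
where $C,C'$ do not depend on $N$ or $r'$. By (b), the limit in $N$ of the right side tends to $0$ as $r'\to\infty$. So for all large $r'$, all influences of $g_1^z,\dots,g_r^z$ are at most $\tau$, except for another $\eta$-fraction of $z$.

Each $z^i$ is uniform under $\lambda$. Lemma \ref{lem-hit} therefore gives
\[\Lambda_{\bm L}(G_1,\dots,G_m)\ge\int\Psi\Bigl(\min_i\E(G_i\mid\zeta_1,\dots,\zeta_{r'})(z^i)\Bigr)\,d\lambda-(2m+1)\eta.\]
Let $r'\to\infty$. By martingale convergence, the conditional expectations tend to $\E(G_i\mid\zeta)$, which is within $\eta$ of $\varphi_{\psi(i)}$ in $L^1$. Since $\Psi$ is uniformly continuous, letting $\eta\to0$ completes the proof.
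\end{proof}

\section{Proof of the removal lemma}

\begin{proof}[Proof of Theorem \ref{thm-removal}]
The set $\cH$ is countable, so we may enumerate it. Suppose that the theorem fails for some $\epsilon$. Then for each $N$ there is a coloring $f_N\colon V_N\to[R]$ in which the first $N$ patterns have density at most $1/N$, but every recoloring of at most an $\epsilon$-fraction of $V_N$ has an instance of some $H\in\cH$. Form the limit objects of Section \ref{sec-limit}. Every $H\in\cH$ has limiting density $0$.

Let $Y_c$ be the indicator of $\{\varphi_c>0\}$, and let $Y_c^r$ be its conditional expectation given the first $r$ terms of the sequence. Almost everywhere we have $\varphi_c\le Y_c$ and $\sum_cY_c\ge1$.

\textbf{Selecting subatoms.}
Put $\eta=\epsilon/(8R)$, and choose $r$ so that $\norm{Y_c-Y_c^r}_1\le\eta$ for every $c$. For all $r'\ge r$ we then have
\begin{equation}\label{eq-mart}
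\norm{Y_c^{r'}-Y_c^r}_1\le\eta\qquad\text{and}\qquad2\,\E\,Y_c^{r'}(1-Y_c^{r'})\le2\,\E\,Y_c^{r}(1-Y_c^{r})=\norm{Y_c-Y_c^r}_1\le\eta.
\end{equation}
Put $\beta=1/(mR)$. Call $z\in\F_p^{r'}$ \emph{regular} if for each $c$, the value $Y_c^{r'}(z)$ is less than $\beta$ or greater than $1-\beta$. By martingale convergence we can fix $r'$ such that less than a $p^{-r}/4$-fraction of all $z$ are irregular.

Choose $b\in\F_p^{r'-r}$ uniformly at random. With probability more than $3/4$, the vector $(a,b)$ is regular for every $a\in\F_p^r$. By \eqref{eq-mart}, the quantity
\[E(b)=\sum_c\E_{a\in\F_p^r}\Bigl(\bigl|Y_c^r(a)-Y_c^{r'}(a,b)\bigr|+2Y_c^{r'}(a,b)\bigl(1-Y_c^{r'}(a,b)\bigr)\Bigr)\]
has mean at most $2R\eta=\epsilon/4$. Fix $b$ such that all $(a,b)$ are regular and $E(b)<\epsilon$.

\textbf{Recoloring.}
Say that the color $c$ is \emph{allowed} at $a\in\F_p^r$ if $Y_c^{r'}(a,b)>1-\beta$. Some color satisfies $Y_c^{r'}(a,b)\ge1/R\ge\beta$, so by regularity some color is allowed at each $a$. For $x\in V_N$ put $a(x)=(\zeta_1(x),\dots,\zeta_r(x))$. Define $f_N'$ by keeping $f_N(x)$ if it is allowed at $a(x)$, and otherwise replacing it by a color that is allowed.

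If $c$ is not allowed at $a$, then $Y_c^{r'}(a,b)<\beta\le1/2$, so $Y_c^r(a)$ is at most the corresponding summand of $E(b)$. Since $\varphi_c\le Y_c$, the fraction of recolored points has limit at most $E(b)<\epsilon$. Fix $N$ for which this fraction is less than $\epsilon$.

\textbf{Proof of correctness.}
By the choice of $f_N$, the coloring $f_N'$ has an instance $(x,y)$ of some $H=(\bm L,\psi)\in\cH$. Put $a^i=a(L_i(x,y))$. Then $\psi(i)$ is allowed at $a^i$ for each $i$. Consider the event that $z^i$ begins with $(a^i,b)$ for every $i\in[m]$. It has positive $\lambda$-measure: Lemma \ref{lem-equi}(iii) applies to the first $r$ terms, and Lemma \ref{lem-equi}(ii) applies to the next $r'-r$.

Condition on this event. The measure $\lambda$ is a product of measures with uniform marginals, so each $z^i$ is uniform among the sequences that begin with $(a^i,b)$. Hence $\varphi_{\psi(i)}(z^i)=0$ with conditional probability less than $\beta\le1/m$. By the union bound, all $m$ values $\varphi_{\psi(i)}(z^i)$ are positive on a set of positive $\lambda$-measure. Proposition \ref{prop-count} now shows that $H$ has positive limiting density, a contradiction.
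\end{proof}

\section{Proof of the testing and density results}

In this section $\nu$ is the uniform distribution on $D$.

\begin{proof}[Proof of Theorem \ref{thm-test}]
Let $\cH$ be the set of forbidden patterns, and fix a probability distribution on $\cH$ that gives every pattern positive mass. The test draws $H=(\bm L,\psi)$ from this distribution and draws a uniform pair $(x,y)\in V\times(D^n)^\ell$. It queries the $m$ points $L_i(x,y)$, and rejects if $(x,y)$ is an $H$-instance.

A function with the property is never rejected. If $f$ is $\epsilon$-far from the property, then by Theorem \ref{thm-removal} some pattern in the finite set $\cH_\epsilon$ has density more than $\delta$. So the rejection probability is bounded below by a positive number that does not depend on $f$ or $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ap}(i)]
Color $A$ red and its complement blue. Apply Theorem \ref{thm-removal} to the all-red $k$-term progression, with $\epsilon=\delta/2$. A coloring with no instance has no red point, because $y=0$ is permitted. So no recoloring of a $\delta/2$-fraction of $V$ removes all instances, and the density of the pattern is bounded below. There are only finitely many sets $D$, so the bound can be taken to depend only on $p,k,\delta$.
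\end{proof}

For part (ii) we use a density increment argument in the manner of \cite{Gow01}. A \emph{cell} of dimension $t$ is a coset of a subspace spanned by $t$ nonzero $\{0,1\}$-vectors with disjoint supports. We identify it with $\F_p^t$ in the natural way. Since $0\in D$, a progression in $\F_p^t$ with difference in $D^t\setminus\{0\}$ corresponds to a progression with difference in $D^n\setminus\{0\}$. A cell inside a cell is again a cell.

\begin{lemma}\label{lem-cells}
For $1\le d<p$ there is $c=c(p,d)>0$ such that the following holds for large $n$. For every polynomial $P$ on $\F_p^n$ of degree at most $d$, there is a partition of $\F_p^n$ into cells of dimension at least $cn^{1/d!}$ on each of which $P$ is constant.
\end{lemma}

\begin{proof}
Take $t$ disjoint blocks of $d^2pt^{d-1}$ coordinates each, where $t=\lfloor(n/d^2p)^{1/d}\rfloor$. We choose a nonzero $\{0,1\}$-vector $w_j$ in the $j$th block for $j=1,\dots,t$ in turn. We require that $\partial P$ vanish on every $d$-tuple from $\{w_1,\dots,w_j\}$ that includes $w_j$.

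This imposes at most $dt^{d-1}$ polynomial equations on $w_j$, each of degree at most $d$ and with no constant term. Write $w_j$ as the coordinatewise $(p-1)$th power of an unknown vector. The Chevalley--Warning theorem then gives a nonzero solution.

The form $\partial P$ vanishes on the span of $w_1,\dots,w_t$, so $P$ has degree less than $d$ on each coset of this span. Apply induction on $d$ inside each coset.
\end{proof}

We also need the following theorem of Mili\'cevi\'c \cite{Mil26}. If $s<p$, and $f$ is a $1$-bounded function on $\F_p^n$ with $\norm f_{U^s}\ge\delta$, then $\abs{\E fe(-P)}\ge\exp(-C\log^C(2/\delta))$ for some polynomial $P$ of degree less than $s$, where $C=C(p,s)$.

\begin{proof}[Proof of Theorem \ref{thm-ap}(ii)]
Constants here depend only on $p$ and $k$. Suppose that $A$ has density exactly $\delta$ and contains no progression with difference in $D^n\setminus\{0\}$. Suppose also that $n\ge C\log(2/\delta)$ for a large constant $C$. Then the progression count $\Lambda_{\bm L}(1_A,\dots,1_A)=\delta|D|^{-n}$ is at most $\delta^k/2$.

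Put $f=1_A-\delta$. Telescoping and Lemma \ref{lem-vn} give $U_{k-1,\alpha}(f)\ge(\delta/2)^{O(1)}$. A set $S\sim\alpha$ has size less than $\alpha n/2$ with probability exponentially small in $n$. So some $S$ of size at least $\alpha n/2$ satisfies $[f]_{V_S,\dots,V_S}\ge(\delta/2)^{O(1)}$.

This quantity is the average of $\norm{f|_X}_{U^{k-1}}^{2^{k-1}}$ over the cosets $X$ of $V_S$. By Mili\'cevi\'c's theorem there are polynomials $P_X$ of degree at most $k-2$ such that
\[\E_X\abs{\E_{x\in X}f(x)e(-P_X(x))}\ge\eta:=\exp(-C'\log^{C'}(2/\delta)).\]
Partition each $X$ by Lemma \ref{lem-cells}. The mean of $f$ on the cell containing a random point has average $0$, and its absolute value has average at least $\eta$. So $A$ has density at least $\delta+\eta/2$ on some cell of dimension at least $n^{c'}$, where $c'>0$ is a constant.

We can repeat this step at most $2/\eta$ times. Hence $n^{(c')^{2/\eta}}\le C\log(2/\delta)$, which gives $\log\log n=O(1/\eta)$. For large $n$ and a small enough $c>0$, it follows that $\delta<\exp(-c(\log\log\log n)^c)$.
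\end{proof}

\begin{rem}
For short progressions the same proof gives more. When $k=3$ we can take $\eta=(\delta/2)^{O(1)}$, and the dimension drops only by a constant factor at each step. The resulting density bound is $O((\log n)^{-c})$, which improves the bound of \cite{BKM24}. When $k=4$, the polynomial inverse theorem for the $U^3$ norm \cite{GGMT24} gives the bound $O((\log\log n)^{-c})$.
\end{rem}

\end{document}
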